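\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\rmi}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[Schr\"odinger operators on scale-free trees]
{The localization threshold for discrete Schr\"odinger operators
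on scale-free random trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{adjacency matrix, discrete Schr\"odinger operators, random trees,
scale-free graphs, absolutely continuous spectrum, Anderson localization}

\begin{document}
\begin{abstract}
We determine the spectral type at high energy of the adjacency matrix of a
Galton--Watson tree without leaves whose offspring probabilities $p_n$ vary
regularly with index in $(-2,-1)$. The spectrum is purely absolutely continuous
where $4|E|^3p_{\lfloor E^2\rfloor}\log|E|$ stays above $1$, and pure point
where this quantity stays below $1$. The critical offspring tail is therefore
$1/(\sqrt n\log n)$, constant included. For scale-free networks, this places
the transition at the degree exponent $5/2$. We also obtain random trees on
which the two spectral types alternate infinitely often. Any bounded i.i.d.\
potential may be added. When leaves are allowed, we prove that absolutely
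continuous spectrum is present above the same threshold, outside a set of
energies of density zero.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The quantum dynamics on a graph of unbounded degree raises two questions. The
first is whether the Hamiltonian is essentially self-adjoint. The second is
whether its states are localized or extended. Gol\'enia and Schumacher
\cite[Proposition 1.3]{GS} answered the first one for random trees whose
offspring has finite expectation. In this paper we study the second one, for
trees whose offspring has infinite expectation.

We first describe the model. Let $\xi$ be a random variable in
$\N=\{0,1,\dots\}$ and let $p_n:=\Pb(\xi=n)$. Throughout, we assume that
\begin{equation}\label{e:RV}
 n\mapsto n^{1+\alpha}p_n\ \text{ is slowly varying at infinity, for some }
 \alpha\in(0,1).
\end{equation}
Let $G$ be the \emph{Galton--Watson tree} with root $o$, in which the numbers
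of \emph{sons} of the vertices are independent copies of $\xi$. We write
$x\sim y$ for neighbors, $|x|$ for the distance to $o$, and
$S_k:=\{x:|x|=k\}$. The tree has \emph{no leaves} if $p_0=0$. Let $(\Vc(x))_x$
be i.i.d.\ real variables, independent of $G$ and bounded in modulus by a
constant $v_*$. Their law is otherwise arbitrary, and $\Vc=0$ is the main
example. We consider the \emph{discrete Schr\"odinger operator}
\begin{equation*}
 H:=\Ac_G+\Vc,\qquad (\Ac_Gf)(x):=\sum_{y\sim x}f(y),
\end{equation*}
in $\ell^2(G)$. It is almost surely essentially self-adjoint on the finitely
supported functions, see Section~\ref{s:green}. We keep the letter $H$ for the
closure and denote by $\mu_x$ the spectral measure of the vector $\delta_x$.

These trees describe the local structure of \emph{scale-free} networks. In a
uniform random graph in which the proportion of vertices of degree $k$ behaves
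like $k^{-\tau}$, the offspring of a typical neighbor satisfies \eqref{e:RV}
with $\alpha=\tau-2$. So \eqref{e:RV} corresponds to the range $2<\tau<3$, where
the degrees have finite mean and infinite variance.

A vertex with $n$ sons creates states of energy close to $\pm\sqrt n$. Since
such vertices are rare, one may expect the upper part of the spectrum to be
localized, as Arras and Bordenave \cite{AB} do for Poisson offspring. Under
\eqref{e:RV}, the answer is decided by the function
\begin{equation*}
 \Lambda(E):=4\,|E|^3\,p_{\lfloor E^2\rfloor}\,\log|E| .
\end{equation*}
Given $\eps\in(0,1)$ and $E_0>1$, set
\begin{equation*}
 I_+:=\{|E|\ge E_0:\Lambda(E)\ge1+\eps\},\qquad
 I_-:=\{|E|\ge E_0:\Lambda(E)\le1-\eps\}.
\end{equation*}
Here is the main result. Its proof is completed in Section~\ref{s:types}.

\begin{theorem}\label{t:main}
Assume \eqref{e:RV} and $p_0=0$. For every $\eps\in(0,1)$ there is a
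deterministic $E_0$ such that, almost surely:
\begin{enumerate}
\item The spectrum of $H$ contains $\{|E|\ge E_0\}$.
\item On $I_+$ the spectrum is purely absolutely continuous, and the density of
$\mu_o$ is positive almost everywhere.
\item On $I_-$ the spectrum is pure point. The eigenvalues are simple, and the
eigenfunctions satisfy $\sum_x(1-\eps/2)^{-|x|}|f(x)|^2<\infty$.
\end{enumerate}
\end{theorem}

By Karamata's theorem, $\Lambda(\sqrt n)\sim2\alpha\sqrt n\,\log n\,\Pb(\xi>n)$.
This tends to $\infty$ if $\alpha<1/2$ and to $0$ if $\alpha>1/2$. We deduce the
exact threshold.

\begin{corollary}\label{c:tail}
Assume \eqref{e:RV} and $p_0=0$. Outside a deterministic compact set, the
spectrum of $H$ is almost surely
\begin{equation*}
 \begin{cases}
 \text{purely absolutely continuous,}&\text{if }\
   \liminf_n\sqrt n\,\log n\,\Pb(\xi>n)>1,\\
 \text{dense pure point,}&\text{if }\
   \limsup_n\sqrt n\,\log n\,\Pb(\xi>n)<1.
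 \end{cases}
\end{equation*}
\end{corollary}

In particular, the high energies are extended for $2<\tau<5/2$, however strong
the bounded potential is, and localized for $5/2<\tau<3$, even without a
potential. Both phases can occur on one tree. Take $p_0=0$ and
$p_n=(2+\sin\log\log n)/(4n^{3/2}\log n)$ for large $n$. Then
$\Lambda(E)=1+\frac12\sin\log\log E^2+o(1)$, which gives the following.

\begin{corollary}
There is a Galton--Watson tree whose adjacency matrix almost surely has purely
absolutely continuous spectrum on infinitely many intervals, and dense pure
point spectrum on infinitely many intervals which alternate with them.
\end{corollary}

If $p_0>0$ and $\Vc=0$, then $\pm\sqrt n$ is an eigenvalue of the infinite tree
for all large $n$, with a finitely supported eigenfunction. So the second point
of Theorem~\ref{t:main} cannot hold as stated. In Section~\ref{s:leaves} we
prove the following substitute.

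\begin{theorem}\label{t:leaves}
Assume \eqref{e:RV} only. There is a deterministic set $\Ec\subset\R$, whose
intersection with $\{R\le|E|\le2R\}$ has measure at most $R^{1-\alpha/4}$ for
large $R$, with the following property. For every $\eps\in(0,1)$ there is $E_0$
such that, almost surely on the event that $G$ is infinite, the absolutely
continuous part of $\mu_o$ has a positive density almost everywhere on
$I_+\setminus\Ec$.
\end{theorem}

We leave open the converse in the presence of leaves, the window where
$\Lambda(E)\to1$, and the bounded energies.

Let us compare with earlier work. Following Klein's theorem \cite{Kl} on the
Anderson model, absolutely continuous spectrum on Galton--Watson trees was
obtained in \cite{Ke, Bo1, AB}, on bounded sets of energies and for offspring
concentrated around its mean. Becker and Oltman \cite{BO} proved its absence for
slightly supercritical percolation on regular trees. Bordiga, Cipolloni and
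Salvi \cite{BCS} showed that the averaged measure $\E\mu_o$ has an absolutely
continuous part when $1<\E\xi<\infty$, which does not decide the type of
$\mu_o$. We know of no published result on the almost sure spectral type when
$\E\xi=\infty$. For finite scale-free graphs, the exponent $5/2$ is known to
govern the largest eigenvalue \cite{CLV} and, numerically, its eigenvector
\cite{PC}; see \cite{BK} for semilocalization near the spectral edge. These
works concern energies that grow with the size of the graph.

The factor $4\log|E|$ has the same origin as the logarithm in the localization
threshold of the Anderson model on a regular tree of large degree. That
threshold was predicted in \cite{AAT} and proved by Bapst \cite{Ba}, using the
criterion of Aizenman and Warzel \cite{AW}. Aggarwal and Lopatto \cite{AL}
established the corresponding mobility edge. Heuristically, the link is as
follows. At energy $E$, a vertex with $n$ sons feels an effective potential
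$E-n/E$. A vertex with about $E^2$ sons therefore sees, among them, effective
potentials with density $\lambda=E^3p_{\lfloor E^2\rfloor}$ near $0$. The sum of
the resonant amplitudes is of size $\lambda\int_{1/E<|v|<E}dv/|v|=\Lambda(E)$.

The results of \cite{AW, Ba, AL} require a potential with a density, whereas
our randomness may be entirely discrete. We show that the vertices of large
degree create the missing regularity, with asymptotically exact bounds on the
densities. Localization then follows from fractional moments \cite{AM} and the
argument of Simon and Wolff \cite{SW}. For delocalization we use a nonlinear
inequality for the distribution of the imaginary part of the Green function,
which makes the stability analysis of \cite{AAT} rigorous in our setting.

The paper is organized as follows. Section~\ref{s:general} sets up the
recursion for the Green functions and proves a renewal estimate.
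Section~\ref{s:ac} contains the delocalization argument and the proof of
Theorem~\ref{t:leaves}. In Section~\ref{s:noleaves} we suppose that $p_0=0$,
establish the regularity and the fractional moment bound, and prove
Theorem~\ref{t:main}. Appendix~\ref{s:app} estimates an integral over Jacobi
matrices.

\medskip
\noindent\textbf{Notation:}
Multiplication by $(-1)^{|x|}$ conjugates $\Ac_G+\Vc$ to $-(\Ac_G-\Vc)$, so we
treat only positive energies. We write $z=E+\rmi\eta$ with $\eta>0$, round real
indices down, and put
\begin{equation*}
 N:=E^2,\qquad q:=Np_N,\qquad \rho:=q/E,\qquad \lambda:=qE .
\end{equation*}
Thus $\Lambda(E)=4\lambda\log E$, $q=E^{-2\alpha+o(1)}$ and
$\Pb(\xi\ge N)\sim q/\alpha$. All estimates are meant for $E$ large. The
constants $c,C$ and the terms $o(1)$, which refer to $E\to\infty$, are uniform
in $\eta$. We use freely the uniform convergence theorem, Potter's bounds and
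Karamata's theorem for regularly varying sequences \cite[Chapter 1]{BGT}.

\section{General results}\label{s:general}
\subsection{Essential self-adjointness and Green functions}\label{s:green}
The adjacency matrix of a unimodular random locally finite graph is almost
surely essentially self-adjoint \cite[Proposition 2.2]{Bo2}. This applies to the
unimodular Galton--Watson tree whose root has $n+1$ sons with probability
proportional to $p_n/(n+1)$. The subtree of its first son has the law of $G$.
Removing finitely many edges and adding a bounded potential do not change the
deficiency indices, and these add up over connected components, cf.\
\cite[Lemma 2.1]{GS}. Hence, almost surely, $H$ is essentially self-adjoint, and
so is its restriction to every component obtained by removing finitely many
edges.

Set $g(x,y;z):=\langle\delta_x,(H-z)^{-1}\delta_y\rangle$. Let $\Gamma_x(z)$ be
the diagonal Green function at $x$ of the subtree formed by $x$ and its
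descendants. The resolvent identity gives
\begin{equation}\label{e:rec}
 \Gamma_x=-\frac1{\Theta_x},\quad
 \Theta_x:=z-\Vc(x)+\sum_{y\text{ son of }x}\Gamma_y,\qquad
 g(o,x_k)=(-1)^k\prod_{j=0}^k\Gamma_{x_j},
\end{equation}
where $o=x_0,\dots,x_k$ is a path without repetition. Recall that the Stieltjes
transform of a nonzero finite measure has finite nonzero boundary values almost
everywhere, that their imaginary part is $\pi$ times the density of the
absolutely continuous part, and that the singular part is carried by the set
where the imaginary part tends to infinity.

Call $E$ \emph{typical} if $\Gamma_o(E+\rmi0)$ exists in $\C\setminus\{0\}$
almost surely. By Fubini's theorem, almost every $E$ is typical. At such an
energy, $\im\Gamma_o=|\Gamma_o|^2\sum_{y\in S_1}\im\Gamma_y$. So $\im\Gamma_o$
vanishes on finite trees, and $\Pb(\im\Gamma_o=0)$ is a fixed point of the
generating function of $\xi$. This gives the usual alternative:
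\begin{equation}\label{e:01}
 \im\Gamma_o(E+\rmi0)=0\text{ a.s.},\quad\text{or}\quad
 \im\Gamma_o(E+\rmi0)>0\text{ a.s.\ on }\{G\text{ is infinite}\}.
\end{equation}

\subsection{A recursion on the real line}
We use a classical device, see e.g.\ \cite{MD, Ba}. Given a random variable $w$
with $\im w\ge0$, set $\widehat w:=\re w+\zeta\im w$, where $\zeta$ is an
independent standard Cauchy variable. Given $w$, the law of $\widehat w$ is the
harmonic measure of the upper half-plane $\C_+$ seen from $w$. Hence, in law,
this operation commutes with independent sums and with $w\mapsto-1/w$. If
$\im w\ge\eta$, then $\widehat w$ has a continuous density, whose value at $0$
is $\pi^{-1}\E\im(-1/w)$.

Let $D$ be a nonzero real random variable. Let $Y_1,Y_2,\dots$ be copies of
$1/D$ and let $\omega$ be a copy of $\Vc(o)$. Take these variables, $\zeta$ and
$\xi$ independent. We put
\begin{equation*}
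 R_n:=\omega+\eta\zeta+Y_1+\dots+Y_n
\end{equation*}
and denote by $f_n$ the density of $R_n$. Let $\Tc_z$ be the map which sends the
law of $D$ to the law of $E-R_\xi$. By \eqref{e:rec}, the law of
$\widehat\Theta_o(z)$ is a fixed point of $\Tc_z$.

\begin{lemma}\label{l:conv}
For every initial law, the iterates of $\Tc_z$ converge in total variation to
the law of $\widehat\Theta_o(z)$.
\end{lemma}
\begin{proof}
Replace the $\Theta_x$, $x\in S_k$, by independent copies of $D$ and run
\eqref{e:rec} up to the root. Call the result $\Theta^{(k)}$. The law of
$\widehat\Theta^{(k)}$ is the $k$-th iterate. Moreover, $-1/\Theta^{(k)}$ is the
Green function at $o$ of the restriction of $H$ to $\{|x|<k\}$, with a modified
real potential on $S_{k-1}$. These operators, extended by $0$, converge to $H$
on a core, hence in the strong resolvent sense \cite[Theorem VIII.25]{RS}. So
$\Theta^{(k)}\to\Theta_o$ in $\C_+$ almost surely, and the corresponding Poisson
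kernels converge in $L^1(\R)$.
\end{proof}

\subsection{A renewal estimate}
At high energy, most Green functions are close to $-1/E$. We say that a real
random variable $Z$ is \emph{concentrated} if
\begin{equation}\label{e:conc}
 \E\min(N^4,|Z-1|)\le E^{-\alpha/8}.
\end{equation}
We write $\psi(t):=\E e^{\rmi tZ}$ and
$\widetilde\chi(t):=\int\chi(u)e^{\rmi tu}\,du$.

\begin{lemma}\label{l:renewal}
Let $\chi\in\Cc_c^\infty(0,\infty)$. Uniformly in $M\in[N,N^3]$ and in the
concentrated variable $Z$,
\begin{equation*}
 \int_{-1}^1\Bigl|\sum_n\chi(n/M)\psi(t)^n-M\widetilde\chi(Mt)\Bigr|\,dt=o(1).
\end{equation*}
\end{lemma}
\begin{proof}
For $|t|\ge2N^{-4}$, we have
$|\psi(t)-e^{\rmi t}|\le\E\min(2,|t||Z-1|)\le|t|E^{-\alpha/8}$. Substitute
$t=\tau/M$. For fixed $\tau\ne0$, this bound and the convergence of Riemann sums
show that $M^{-1}\sum_n\chi(n/M)\psi(\tau/M)^n$ tends to $\widetilde\chi(\tau)$.
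This expression is bounded. For $1\le|\tau|\le M$ we have
$|1-\psi(\tau/M)|\ge|\tau|/(2M)$, while two summations by parts give
$|1-\psi|^2\,|\sum_n\chi(n/M)\psi^n|\le C/M$. So the expression is
$O(\tau^{-2})$ there, and dominated convergence applies.
\end{proof}

\section{Existence of absolutely continuous spectrum}\label{s:ac}
\subsection{Instability of real boundary values}
Leaves are allowed in this section.

\begin{proposition}\label{p:unstable}
Given $\eps\in(0,1)$, take $E_0$ large enough, and let $E\in I_+$ be typical.
Then $Z:=-E\,\Gamma_o(E+\rmi0)$ cannot be both almost surely real and
concentrated.
\end{proposition}
\begin{proof}
Suppose that it is. Fix $\delta\in(0,1/10)$ with $(1-7\delta)(1+\eps)>1$, and set
\begin{equation*}
 m:=\lfloor(1-\delta)N\rfloor,\qquad W:=\delta E/10,\qquad \ell:=W/8 .
\end{equation*}
Let $\Gamma_1,\Gamma_2,\dots$ be independent copies of the function $\Gamma_o$,
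with boundary values $-Z_i/E$. On $\{\xi>m\}$ we write $\Theta_o=Q+Q'$, where
\begin{equation*}
 Q:=\frac mE+\sum_{i\le m}\Gamma_i(z),\qquad
 Q':=z-\omega-\frac mE+\sum_{m<i\le\xi}\Gamma_i(z).
\end{equation*}
The variable $Q$ is independent of $(\xi,Q')$. We shall show that
\begin{equation*}
 u(y):=\Pb(|Q|\le W,\ \im Q\ge y)
\end{equation*}
stays away from $0$ as $\eta\to0$, for some fixed $y>0$. This is absurd, because
$\im Q\to0$ almost surely. From now on $E$ is large and fixed, and $\eta$ is
small depending on $E$.

\emph{Step 1: the law of $Q'$.} We claim that, for all intervals
$I\subset[-2W,2W]$,
\begin{equation}\label{e:spread}
 \Pb(\xi>m,\ \re Q'\in I,\ \im Q'\le1)\ge(1-3\delta)\rho\,(|I|-10/E).
\end{equation}
As $\eta\to0$, the variable $Q'$ tends to a real variable $Q'_0$. Given $\omega$
and $\xi=m+n$, the event $Q_0'\in I$ says that a sum of $n$ copies of $Z$ lies
in an interval $I'\subset[\delta N/2,3\delta N/2]$. This interval has length
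$E|I|$ and does not depend on $n$. Choose $\chi\in\Cc_c^\infty(0,2\delta)$ with
$0\le\chi\le1$ and $\chi=1$ on $[\delta/2,3\delta/2]$. Let $\varphi$ be
Selberg's minorant \cite{Va}: it satisfies $\varphi\le\bone_{I'}$ and
$\int(\bone_{I'}-\varphi)=2\pi$, and $\widetilde\varphi$ is supported in
$[-1,1]$. By Fourier inversion and Lemma~\ref{l:renewal},
\begin{align*}
 \sum_n\chi(n/N)\,\Pb(Z_1+\dots+Z_n\in I')
 &\ge\int\chi(x/N)\varphi(x)\,dx-o(1)\|\varphi\|_1\\
 &\ge(1-\delta)(|I'|-7).
\end{align*}
For $n\le2\delta N$ we have $p_{m+n}\ge(1-2\delta)\rho/E$. Therefore
$\Pb(\xi>m,\,Q_0'\in I)\ge(1-3\delta)\rho(|I|-7/E)$. For small $\eta$, we also
have $\Pb(\xi>m,\,|Q'-Q'_0|>1/E)\le\rho/(2E)$. Shrinking $I$ by $1/E$ at each
end yields \eqref{e:spread}.

\emph{Step 2: a closed inequality.} Put
$r(y):=\Pb(|\Gamma_o|\le W/2,\ \im\Gamma_o\ge y)$. By \eqref{e:conc} and
Markov's inequality, $\sum_{i\le m}|Z_i-1|\le\delta N/40$ with probability
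$1-o(1)$. So, for small $\eta$, each of the variables $Q$ and $Q-\Gamma_i$ has
modulus at most $W/2$ with probability at least $1-\delta$. Using independent
auxiliary variables, thin the events $\{|\Gamma_i|\le W/2,\ \im\Gamma_i\ge y\}$
to events $B_i$ of probability $\min(r(y),\delta/m)$. For $i\le m$, consider the
event that $B_i$ occurs, that no other $B_j$ with $j\le m$ occurs, and that
$|Q-\Gamma_i|\le W/2$. These $m$ events are disjoint, and we obtain
\begin{equation}\label{e:ur}
 u(y)\ge(1-2\delta)\min\bigl(m\,r(y),\delta\bigr).
\end{equation}

Next let $y\le y_0:=1/(4\ell^2(W+1))$. Condition on $Q$, suppose that
$|Q|\le W$, and set $t:=\min(\ell,\sqrt{\im Q/y})$. Suppose that $t\ge1/\ell$.
By \eqref{e:spread}, applied to two intervals, the event
\begin{equation*}
 \xi>m,\qquad \im Q'\le1,\qquad
 \frac1{4\ell}\le|\re\Theta_o|\le t-\frac1{4\ell}
\end{equation*}
has conditional probability at least $2(1-3\delta)\rho(t-1/\ell)$. On this event
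$|\Gamma_o|\le4\ell=W/2$. Moreover $\sigma:=\im\Theta_o$ lies in $[yt^2,W+1]$,
so that
\begin{equation*}
 y|\Theta_o|^2\le\sigma\Bigl(1-\frac1{4\ell^2}\Bigr)+y\sigma^2\le\sigma .
\end{equation*}
This means that $\im\Gamma_o\ge y$. Averaging over $Q$, we find
$r(y)\ge2(1-3\delta)\rho\int_{1/\ell}^\ell u(yv^2)\,dv$.

We combine this with \eqref{e:ur} and $m\rho\ge(1-2\delta)\lambda$. Set
$U(\tau):=u(e^\tau)$, $L:=\log\ell$ and $\kappa:=4(1-7\delta)\lambda L$. For
$\tau\le\log y_0$, we get
\begin{equation}\label{e:KPP}
 U(\tau)\ge\min\bigl(\delta/2,\ \Kc U(\tau)\bigr),\qquad
 \Kc U(\tau):=\frac\kappa{2L}\int_{-L}^LU(\tau+2w)e^w\,dw .
\end{equation}
Since $E\in I_+$ and $L\sim\log E$, we have $\kappa>1$.

\emph{Step 3: propagation.} We slide a compactly supported subsolution, as in
the theory of population fronts \cite{We}. Let
$k(\tau):=e^{-\tau/2}(B-|\tau|)_+$, where $B$ is so large that
$\kappa(B-4L)>B$. Then $e^{\tau/2}\Kc k(\tau)$ is $\kappa$ times the mean of
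$(B-|\cdot|)_+$ over $[\tau-2L,\tau+2L]$. If $|\tau|<2L$, this mean is at least
$B-4L$. If $2L\le|\tau|\le B$, it is positive and, by convexity, at least
$B-|\tau|$. Thus $\Kc k>k$ on $[-B,B]$. By compactness, there is $h>0$ with
$\Kc k\ge k(\cdot-h)$ on $\R$.

Fix $c>0$ with $ck\le\delta/2$, and put $\tau_*:=\log y_0-B$. None of
$B,h,c,\tau_*$ depends on $\eta$. As $\eta>0$, we have $\im Q>0$ and
$U(-\infty)=\Pb(|Q|\le W)\ge1-\delta$. Hence the inequality
$U\ge ck(\cdot-\tau_*+jh)$ holds for some large integer $j$. By \eqref{e:KPP},
if it holds for some $j\ge1$, then it holds for $j-1$. We arrive at
$U(\tau_*)\ge cB$ for all small $\eta$, which is the announced contradiction.
\end{proof}

\subsection{Trees with leaves}\label{s:leaves}
An average over the energy shows that \eqref{e:conc} holds for most $E$.

\begin{proof}[Proof of Theorem~\ref{t:leaves}]
Let $\Ec$ be the set of energies for which
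$Z=-E\,\Gamma_o(E+\rmi0)$, now possibly complex, violates \eqref{e:conc}. By
Proposition~\ref{p:unstable}, \eqref{e:01} and Fubini's theorem, it is enough to
estimate the measure of $\Ec\cap[R,2R]$.

Let $a$ be the mass and $F$ the Stieltjes transform of the restriction of
$\mu_o$ to $\{|t|>\sqrt R\}$. Since $\int t^2\,d\mu_o\le\xi+v_*^2$, we have
$\E a\le\E\min(1,(\xi+v_*^2)/R)\le CR^{-\alpha/2}$. For $E\in[R,2R]$,
\begin{equation*}
 |Z-1|\le2R^{-1/2}+a+2R\,|F(E+\rmi0)| .
\end{equation*}
The weak type inequality $|\{E:|F(E+\rmi0)|>y\}|\le Ca/y$ now gives
\begin{equation*}
 \frac1R\int_R^{2R}\E\min(E^8,|Z-1|)\,dE\le CR^{-1/2}+C\log R\ \E a
 \le CR^{-\alpha/2}\log R .
\end{equation*}
By Markov's inequality,
$|\Ec\cap[R,2R]|\le CR^{1-3\alpha/8}\log R=o(R^{1-\alpha/4})$.
\end{proof}

\section{The case of a tree without leaves}\label{s:noleaves}
In this section $p_0=0$ and $0<\eta\le E^{-10}$.

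\subsection{An invariant class of laws}
We control the law of $\widehat\Theta_o$ by exhibiting a set of laws which is
stable under $\Tc_z$. Put
\begin{equation*}
 \gamma:=\frac\alpha4,\qquad \beta:=\frac q{(\log E)^2},\qquad
 t_0:=E^{36/\gamma},\qquad C_0:=1+\E(\xi+1+\sqrt{v_*})^{2\gamma}.
\end{equation*}
The exponent $\beta$ is small, but $\beta N=E^{2-2\alpha+o(1)}$ is large. This
is the essential use of $\alpha<1$.

\begin{definition}
An absolutely continuous real random variable $D$ is \emph{regular} if:
\begin{itemize}
\item[(R1)] its density lies between $\rho/3$ and $5\rho$ on $[-E/2,E/2]$;
\item[(R2)] $\E|D-E|^\gamma\le C_0$;
\item[(R3)] $|\E e^{\rmi h(D)}|\le(t/t_0)^{-\beta}$ for all $t>0$ and all real
M\"obius maps $h$ such that $|h'(y)|\ge t/(1+y^2)$ for all $y$.
\end{itemize}
\end{definition}

In the next two lemmas $D$ is regular, $Z:=E/D$, and the estimates are uniform
in $D$.

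\begin{lemma}\label{l:smooth}
The variable $Z$ is concentrated. For $n\ge N$,
\begin{equation}\label{e:sup}
 \|f_n\|_\infty\le\frac{CE}{nq}\le E,\qquad \|f_n'\|_\infty\le CE^2 .
\end{equation}
For $\chi\in\Cc_c^\infty(0,\infty)$, uniformly in $x\in\R$ and $M\in[N,N^3]$,
\begin{equation}\label{e:local}
 \sum_n\chi(n/M)f_n(x)=E\,\bigl(\chi(xE/M)+o(1)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
If $|D|\ge E/2$, then $|Z-1|\le3(|D-E|/E)^\gamma$. Otherwise
$|Z-1|\le2E/|D|$. By (R1) and (R2), the left side of \eqref{e:conc} is at most
$3C_0E^{-\gamma}+Cq\log E$. So $Z$ is concentrated.

For $t>0$ and $\vartheta:=\arg\psi(t)$, the lower bound in (R1) gives
\begin{equation*}
 1-|\psi(t)|\ge\frac q3\int_0^{1/2}\bigl(1-\cos(t/v-\vartheta)\bigr)dv
 =\frac{qt}3\int_{2t}^\infty\frac{1-\cos(w-\vartheta)}{w^2}\,dw
 \ge cq\min(t,1).
\end{equation*}
By (R3) with $h(y)=Et/y$, we have $|\psi(t)|\le(Et)^{-\beta/2}$ if
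$Et\ge t_0^2$. If $E\le Et\le t_0^2$, the same bound follows from
$e^{-cq}\le t_0^{-\beta}$. Therefore
\begin{equation}\label{e:psi}
 |\psi(t)|\le e^{-cq|t|}\ \text{ for }|t|\le1,\qquad
 |\psi(t)|\le(E|t|)^{-\beta/2}\ \text{ for }|t|\ge1 .
\end{equation}
Let $\phi$ be the characteristic function of $\omega+\eta\zeta$. Then
\begin{equation*}
 f_n(x)=\frac E{2\pi}\int e^{-\rmi tEx}\phi(Et)\psi(t)^n\,dt .
\end{equation*}
For $n\ge N$ we have $nq\ge E^{1-\alpha}$, hence
$E^{-\beta n/2}=e^{-nq/(2\log E)}\le1/(nq)$. So \eqref{e:psi} implies
\eqref{e:sup}. It also shows that the integral in Lemma~\ref{l:renewal} remains
$o(1)$ when it is extended to $\R$. Thus the left side of \eqref{e:local},
divided by $E$, equals $\E\chi((x-\omega-\eta\zeta)E/M)+o(1)$. Since
$E/M\le1/E$, this proves \eqref{e:local}.
\end{proof}

\begin{lemma}\label{l:density}
Let $w_n:=p_n$ and $\alpha':=1+\alpha$, or let $w_n:=(n+1)p_{n+1}$ and
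$\alpha':=\alpha$. For $M\ge N$ and $x\in\R$,
\begin{equation}\label{e:block}
 \sum_{M\le n<2M}w_nf_n(x)\le CEw_N(M/N)^{-\alpha/4}.
\end{equation}
Uniformly in $x\in[E/2,3E/2]$,
\begin{equation}\label{e:dens}
 \sum_{n\ge0}w_nf_n(x)=Ew_N\bigl((x/E)^{-\alpha'}+o(1)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
By Potter's bounds, $w_n\le Cw_N(M/N)^{-7\alpha/8}$ for $M\le n<2M$. If
$M\le N^3$, then \eqref{e:block} follows from \eqref{e:local}. If $M>N^3$, it
follows from \eqref{e:sup}, because $1/q=N^{\alpha+o(1)}\le(M/N)^{5\alpha/8}$.

We now show that the terms $n\le N/8$ are negligible in \eqref{e:dens}. Set
$y_1:=Eq^{1/4}$ and $Y_i':=|Y_i|\bone_{\{2/E<|Y_i|\le y_1\}}$. By (R1), the
density of $Y_i$ is at most $5\rho/y^2$ for $|y|\ge2/E$. The variables with
$|Y_i|\le2/E$ contribute at most $E/4$ to $R_n$. Hence $R_n\ge E/2$ forces one
of the following:
\begin{itemize}
\item $|\eta\zeta|>1$;
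\item $|Y_i|>y_1$ for some $i$;
\item $Y_i'>0$ and $\sum_{j\ne i}Y_j'\ge E/5$ for some $i$.
\end{itemize}
We have $n\,\E Y_1'/y_1\le Cq^{3/4}\log E=o(1)$, and so
\begin{equation*}
 \Pb\Bigl(\sum_{j\le n}Y'_j\ge E/5\Bigr)
 \le e^{-E/(5y_1)}(1+2\E Y_1'/y_1)^n\le2\exp(-q^{-1/4}/5).
\end{equation*}
This is smaller than any power of $1/E$. In each of the three cases, we
integrate first over the variable that was singled out. For $x\ge E/2$, this
yields
\begin{equation*}
 f_n(x)\le\eta+\frac{5n\rho}{y_1^2}+4n\rho E^2\exp(-q^{-1/4}/5)
 \le\frac{5n\rho}{y_1^2}+2E^{-10}.
\end{equation*}
Now $\sum_{n\le N}nw_n\le CN^2w_N$ since $\alpha'<2$. Also
$\sum_{n\le N/8}w_n\le N$ and $Ew_N\ge E^{-3}$. So these terms add up to at most
$CEw_N(q^{1/2}+E^{-5})$.

Finally, fix $B>2$ and take $\chi\in\Cc_c^\infty(0,\infty)$ with $0\le\chi\le1$
and $\chi=1$ on $[1/8,B]$. On the support of $\chi(\cdot/N)$, we have
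$w_n=(1+o(1))w_N(n/N)^{-\alpha'}$. By \eqref{e:local} for
$u^{-\alpha'}\chi(u)$, the sum $\sum_n\chi(n/N)w_nf_n(x)$ has the asymptotics
\eqref{e:dens}. By \eqref{e:block}, the terms $n\ge BN$ contribute at most
$CEw_NB^{-\alpha/4}$. As $B$ is arbitrary, the proof is complete.
\end{proof}

\begin{proposition}\label{p:regular}
For $E$ large and $0<\eta\le E^{-10}$, the variable $\widehat\Theta_o(z)$ is
regular. Moreover,
\begin{equation}\label{e:dos}
 \pi^{-1}\E\im\Gamma_o(z)=(1+o(1))\rho .
\end{equation}
\end{proposition}
\begin{proof}
Let $h$ be as in (R3). Its derivative is monotone on each side of its pole. By
van der Corput's lemma,
\begin{equation}\label{e:vdC}
 \Bigl|\int_Ie^{\rmi h(y)}\,dy\Bigr|\le CR^2/t\quad
 \text{for all intervals }I\subset[-R,R],\ R\ge1.
\end{equation}
It follows that the density $\rho\bone_{[-E/2,E/2]}+(1-q)\bone_{[E,E+1]}$ is
regular. Regularity passes to limits in total variation. In view of
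Lemma~\ref{l:conv}, the first assertion reduces to showing that $D':=E-R_\xi$ is
regular whenever $D$ is.

By \eqref{e:dens}, the density of $D'$ at $v\in[-E/2,E/2]$ is
$\rho((1-v/E)^{-1-\alpha}+o(1))$. This gives (R1). Applied to the fixed point
with $v=0$, it will also give \eqref{e:dos}.

By (R1) for $D$, we have $\E|Y_1|^{1/2}\le1$. Hence
$\E|R_n|^{1/2}\le n+1+\sqrt{v_*}$, and Jensen's inequality gives
$\E|R_n|^\gamma\le(n+1+\sqrt{v_*})^{2\gamma}$. This proves (R2).

For (R3) we may suppose that $t\ge t_0$. Since $\xi\ge1$, we can write
$D'=X-1/D$, with $(X,\xi)$ independent of $D$ and
$\E(1+|X|)^\gamma\le E^{2\gamma}$. The derivative of the M\"obius map
$y\mapsto h(X-1/y)$ has modulus at least $t(1+|X|)^{-2}/(1+y^2)$. We apply (R3)
to $D$ and then use Jensen's inequality:
\begin{align*}
 \bigl|\E[e^{\rmi h(D')};\,\xi<N]\bigr|
 &\le(t/t_0)^{-\beta}\bigl(\E(1+|X|)^{2\beta}-\Pb(\xi\ge N)\bigr)\\
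 &\le(t/t_0)^{-\beta}(E^{4\beta}-q)\le(t/t_0)^{-\beta}(1-q/2).
\end{align*}
On $\{\xi\ge N\}$, the law of $D'$ has a density which is bounded by $CE^2$
together with its derivative, by \eqref{e:sup}. Take $R:=t^{1/6}$. Integrate by
parts on $[-R,R]$ using \eqref{e:vdC}, and use (R2) outside. We get
\begin{equation*}
 \bigl|\E[e^{\rmi h(D')};\,\xi\ge N]\bigr|\le CE^2R^3/t+CR^{-\gamma}
 \le t^{-\gamma/12}\le E^{-3}(t/t_0)^{-\beta}.
\end{equation*}
Since $E^{-3}\le q/2$, the two bounds add up to (R3).
\end{proof}

From now on, $R_n$ and $f_n$ refer to $D=\widehat\Theta_o(z)$.

\subsection{Fractional moments}
We set $\theta:=1-\eps/2$.

\begin{proposition}\label{p:moment}
Given $\eps\in(0,1)$, take $E_0$ large enough. Let $E\in I_-$ and
$s:=1-(\log E)^{-2}$. There is $C_E$ such that, for all $k\in\N$ and
$0<\eta\le E^{-10}$,
\begin{equation*}
 \E\sum_{x\in S_k}|g(o,x;z)|^s\le C_E\,\theta^k .
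\end{equation*}
\end{proposition}
\begin{proof}
Let $J(v_0,\dots,v_k)$ be the Jacobi matrix with diagonal $(v_j)$ and
off-diagonal entries $1$. Given a path $o=x_0,\dots,x_k\in S_k$, put
$v_j:=\Theta_{x_j}-\Gamma_{x_{j+1}}$ for $j<k$ and $v_k:=\Theta_{x_k}$. By
\eqref{e:rec}, $|g(o,x_k)|=|\det J(v_0,\dots,v_k)|^{-1}$. The $v_j$ depend on
disjoint parts of the tree, and a vertex with $n+1$ sons offers $n+1$ ways to
continue the path. So the expectation to be bounded is the integral of
$|\det J|^{-s}$ against a product measure on $\C_+^{k+1}$. Its last factor is
the law of $\Theta_o$. Its other factors equal
$\sum_n(n+1)p_{n+1}\,\mathrm{law}(z-\omega+\Gamma_1+\dots+\Gamma_n)$, where the
$\Gamma_i$ are independent copies of $\Gamma_o$.

If an affine function $A$ has no zero in $\C_+$, then
$\log|A(w)|=\E\log|A(\widehat w)|$ for $w\in\C_+$. By Jensen's inequality,
$|A(w)|^{-s}\le\E|A(\widehat w)|^{-s}$. The determinant is affine in each
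variable, and it does not vanish when $\im v_k>0$ and all $\im v_j\ge0$. We may
thus replace $v_0,\dots,v_k$, in this order, by
$\widehat v_0,\dots,\widehat v_k$. We obtain
\begin{equation*}
 \E\sum_{x\in S_k}|g(o,x)|^s\le\int_{\R^{k+1}}|\det J(v_0,\dots,v_k)|^{-s}\,
 \nu(dv_0)\cdots\nu(dv_{k-1})\,\nu'(dv_k),
\end{equation*}
where $\nu:=\sum_n(n+1)p_{n+1}\,\mathrm{law}(E-R_n)$ and $\nu'$ is the law of
$\widehat\Theta_o$.

We apply Proposition~\ref{p:jacobi} with $W:=\delta E$, $\delta:=\eps/8$, and
$r:=s-1/\log W$. Note that $W^{1-r}\le C$. By \eqref{e:dens} and (R1), both
measures have density at most $d:=(1+2\delta)\lambda$ on $[-W,W]$. It remains to
integrate $|v|^{-r}$ over $\{|v|>W\}$. For $\nu'$, the integral is at most
$W^{-r}=o(1)$. The terms $n<N$ of $\nu$ have mass at most $CNq=C\lambda E$, and
contribute at most $C_\delta\lambda$. The terms $M\le n<2M$, where $M\ge N$,
have density at most $d_M:=C\lambda(M/N)^{-\alpha/4}$ by \eqref{e:block}, and
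mass at most $d_MM/E$. They contribute at most
\begin{equation*}
 2d_M\int_W^{W+M/E}v^{-r}\,dv\le C_\delta\,d_M(M/N)^{\alpha/8}.
\end{equation*}
Summing over $M=2^jN$, we get a total of at most $C_\delta\lambda$. This is
$o(1)$, since $4\lambda\log E\le1$ on $I_-$. The rate given by
Proposition~\ref{p:jacobi} is therefore
\begin{equation*}
 (6W)^{1-s}(4\log W+11)\,d+o(1)\le(1+2\delta)\Lambda(E)+o(1)\le\theta .\qedhere
\end{equation*}
\end{proof}

\subsection{Spectral averaging}\label{s:average}
Fix a compact interval $K\subset[E_0,\infty)$, where $E_0$ is so large that the
preceding results hold for $E\ge E_0-1$. Fix an integer $n_K\ge(1+\max K)^2$. We
call a vertex a \emph{hub} if it has more than $n_K$ sons. Almost surely, hubs
exist.

For $w\sim y$, the \emph{branch} $G_{w|y}$ is the component of $w$ in the graph
obtained by removing $y$. We denote by $g_{w|y}$ the Green function of the
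restriction of $H$ to this branch, by $\Gamma_{w|y}$ its diagonal value at $w$,
and by $\mu_{w|y}$ the corresponding spectral measure. Vertices are labelled by
finite words, so there are countably many possible pairs $(w,y)$.

\begin{lemma}\label{l:average}
The following statements hold almost surely.
\begin{enumerate}
\item For every vertex $y$, the singular parts of the measures $\mu_{w|y}$,
$w\sim y$, are mutually singular on $K$.
\item Suppose that a Lebesgue null set $B_{w|y}\subset K$ is attached measurably
to each branch, and depends only on that branch and its potential. Then
$\mu_y(B_{w|y})=0$ for all hubs $y$ and all $w\sim y$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{e:dos}, $\E\mu_o$ is absolutely continuous on $K$. Among two neighbors
of $y$, at least one is a son. Its measure is a copy of $\mu_o$, independent of
the other branch. So it almost surely gives no mass to the null subset of $K$
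which carries the singular part of the other measure. This proves (1).

For (2), choose $n_K$ sons of $y$ different from $w$. Condition on everything
except their subtrees and $\Vc(y)$. Then $g(y,y)=-1/(\Theta+F)$, where $F$ is
fixed, $\im F\ge0$, and $\widehat\Theta$ has the law of $E-R_{n_K}$. The
conditional expectation of $\pi^{-1}\im g(y,y)$ is the density of
$\widehat\Theta+\widehat F$ at $0$, which is at most $E$ by \eqref{e:sup}. Hence
the conditional expectation of $\mu_y$ is absolutely continuous on $K$. The set
$B_{w|y}$ is fixed by the conditioning, and the claim follows.
\end{proof}

The next lemma transfers information from one hub to the whole tree.

\begin{lemma}\label{l:transfer}
Suppose that the conclusion of Lemma~\ref{l:average}\,(1) holds. Let
$B\subset K$ be a Borel null set. If $\mu_y(B)=0$ for one vertex $y$, then
$\bone_B(H)=0$. Moreover, the eigenvalues of $H$ in $K$ are simple.
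\end{lemma}
\begin{proof}
Put $P:=\bone_B(H)$ and $e:=\sum_{w\sim y}\delta_w=(H-\Vc(y))\delta_y$. Then
$P\delta_y=Pe=0$. Let $H'$ be obtained by deleting the edges at $y$. The range
of $H-H'$ is spanned by $\delta_y$ and $e$. So $P$ commutes with $H'$, and
$H'=H$ on its range. In particular $P=P\bone_B(H')$. By hypothesis, there is a
Borel partition $(B_w)_{w\sim y}$ of $B$ with $\mu_{w|y}(B\setminus B_w)=0$.
Then $\bone_B(H')\delta_w=\bone_{B_w}(H')e$, and hence
$P\delta_w=\bone_{B_w}(H')Pe=0$. Since $G$ is connected, $P=0$.

A multiple eigenvalue has a nonzero eigenfunction which vanishes somewhere. One
of its zeros, say $y$, has a neighbor where it does not vanish. By the
eigenvalue equation at $y$, there are two such neighbors. The restrictions to
the two corresponding branches are eigenfunctions, so two of the measures
$\mu_{w|y}$ share an atom. This is excluded.
\end{proof}

\subsection{The spectral types}\label{s:types}
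\begin{proof}[Proof of Theorem~\ref{t:main}]
We begin with (1). Let $I\subset[E_0,\infty)$ be an open interval with rational
ends. By \eqref{e:dos}, $\mu_o(I)>0$ with positive probability. Since
$|S_k|\to\infty$, almost surely some vertex has three sons whose subtrees have
spectrum in $I$. Deleting the edges at this vertex is a perturbation of rank
two, after which the spectral subspace of $I$ has dimension at least three.
Hence $H$ has spectrum in $I$.

For (2) and (3) it is enough to work in an interval $K$ as in
Section~\ref{s:average}. Let $y$ be a hub.

Let $E\in I_+$ be typical. By Proposition~\ref{p:regular} and
Lemma~\ref{l:smooth}, the variable $-E\,\widehat\Gamma_o(E+\rmi\eta)$ is
concentrated for small $\eta$. If $\Gamma_o(E+\rmi0)$ were almost surely real,
then $-E\,\Gamma_o(E+\rmi0)$ would be concentrated too, by bounded convergence.
Proposition~\ref{p:unstable} forbids this. By \eqref{e:01} and Fubini's theorem,
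almost surely $\im\Gamma_x(E+\rmi0)>0$ for all $x$ and almost all $E\in I_+$.
Take a son $w$ of $y$. By Lemma~\ref{l:average}\,(2), the exceptional set of
$\Gamma_w$ in $I_+\cap K$ is null for $\mu_y$. At the other points of
$I_+\cap K$, the function $|g(y,y)|\le1/\im\Gamma_w$ stays bounded as
$\eta\to0$. So $\mu_y$ is absolutely continuous on $I_+\cap K$.
Lemma~\ref{l:transfer} gives (2).

We turn to (3). Call $E$ \emph{good} for the branch $G_{w|y}$ if the boundary
values below exist and
\begin{equation}\label{e:good}
 \sup_{\eta>0}\frac{\im\Gamma_{w|y}(E+\rmi\eta)}\eta<\infty,\qquad
 \sum_x\theta^{-\mathrm{dist}(w,x)}|g_{w|y}(w,x;E+\rmi0)|^2<\infty .
\end{equation}
For $E\in I_-$, set $\Omega_\eta:=\sum_x\theta^{-|x|}|g(o,x;z)|^2$.
Proposition~\ref{p:moment} gives
$\E\Omega_\eta^{s/2}\le C_E\sum_k\theta^{k(1-s/2)}$. By Fatou's lemma,
$\liminf_{\eta\to0}\Omega_\eta<\infty$ almost surely. The quotient
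$\im\Gamma_o/\eta=\sum_x|g(o,x)|^2$ is monotone in $\eta$ and at most
$\Omega_\eta$. Therefore, almost surely, almost every $E\in I_-$ is good for
every branch that points away from the root. Any other branch is a finite path
with finitely many such branches attached. The relations \eqref{e:rec} hold in
that branch, rooted at $w$, and imply
$\im\Gamma_x/\eta=|\Gamma_x|^2(1+\sum\im\Gamma_{x'}/\eta)$, where $x'$ runs over
the sons of $x$. Boundary values are finite almost everywhere. After finitely
many steps, we see that almost every $E\in I_-$ is good for all branches.

In particular, $g(x,x;E+\rmi0)$ is real for all $x$ and almost all $E\in I_-$.
So there is no absolutely continuous spectrum in $I_-$. By
Lemma~\ref{l:average}\,(2), $\mu_y$-almost every $E\in I_-\cap K$ is good for
all the branches at $y$. At such a point, $F:=\sum_{w\sim y}\Gamma_{w|y}$
satisfies $F(E+\rmi\eta)=F_0+\rmi\eta F_1+o(\eta)$, with $F_0\in\R$ and
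$F_1>0$. Recall that $g(y,y)=-1/(z-\Vc(y)+F)$. If $E-\Vc(y)+F_0\ne0$, then
$g(y,y;E+\rmi0)$ is finite and real, and such points form a null set for
$\mu_y$. Otherwise $\mu_y(\{E\})=1/(1+F_1)>0$. Thus $\mu_y$ is purely atomic on
$I_-\cap K$.

Choose a Borel null set which carries all the $\mu_x$ on $I_-\cap K$, and remove
from it the atoms of $\mu_y$. Lemma~\ref{l:transfer} shows that the spectrum in
$I_-\cap K$ is pure point, and that every eigenvalue $E$ is simple and is an
atom of $\mu_y$. In particular, $E$ is good for the branches at $y$. For
$x\in G_{w|y}$, the eigenfunction satisfies
\begin{equation*}
 \frac{f(x)}{f(y)}=\lim_{\eta\to0}\frac{g(y,x;z)}{g(y,y;z)}
 =-g_{w|y}(w,x;E+\rmi0).
\end{equation*}
Its decay follows from \eqref{e:good}.
\end{proof}

\begin{remark}
The last two subsections use the offspring law only at vertices other than the
root. Theorem~\ref{t:main} therefore remains true if the root is given any other
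offspring law on $\{1,2,\dots\}$. This covers the unimodular Galton--Watson
trees of minimal degree at least two whose offspring law satisfies
\eqref{e:RV}.
\end{remark}

\appendix
\section{An integral over Jacobi matrices}\label{s:app}
The following estimate produces the constant $4$ on the localized side. It is
related to the transfer kernel bounds of \cite{AAT, Ba}. Here the measures may
be infinite, and no regularity is required outside a window.

\begin{proposition}\label{p:jacobi}
Let $W\ge10$, $s\in[1/2,1)$ and $r:=s-1/\log W$. Let $\nu_0,\dots,\nu_k$ be
measures on $\R$ which have a density at most $d$ on $[-W,W]$ and satisfy
$\int_{|v|>W}(2/|v|)^r\,\nu_j(dv)\le a$. Then
\begin{equation*}
 \int|\det J(v_0,\dots,v_k)|^{-s}\prod_j\nu_j(dv_j)\le C_{s,W}(\kappa d+a)^{k+1},
 \quad \kappa:=(6W)^{1-s}(4\log W+11).
\end{equation*}
\end{proposition}
\begin{proof}
Set $h(x):=\min(1,(4W/|x|)^{1/2})$. We claim that, for $0<|b|\le1$ and $x\in\R$,
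\begin{equation}\label{e:schur}
 \int_{-2W}^{2W}|v-x|^{-s}\,h\Bigl(\frac{b^2}{v-x}\Bigr)dv
 \le\kappa\,|b|^{-1/\log W}h(x).
\end{equation}
If $|x|>4W$, the integral is at most $4W(2/|x|)^s\le2(4W)^{1-s}h(x)$. If
$|x|\le4W$, then $h(x)=1$, and the integral is at most
\begin{equation*}
 (6W)^{1-s}\int_{-6W}^{6W}\min\Bigl(1,\frac{\sqrt{4W|v|}}{|b|}\Bigr)\frac{dv}{|v|}
 =(6W)^{1-s}\Bigl(4+2\log\frac{24W^2}{b^2}\Bigr).
\end{equation*}
This is at most $\kappa(1+\log|b|^{-1}/\log W)$, and \eqref{e:schur} follows.

Let $J'$ be a Jacobi matrix of size $n$, with diagonal $v_1',\dots,v_n'$ and
real off-diagonal entries $b_i$ such that $0<|b_i|\le1$. Its determinant is
$e_1\cdots e_n$, where $e_1:=v_1'$ and $e_{i+1}:=v'_{i+1}-b_i^2/e_i$. We
integrate over $v_n'$ first, using
$\int_{-2W}^{2W}|v-x|^{-s}dv\le C_{s,W}h(x)$. Then we apply \eqref{e:schur} to
$v'_{n-1},\dots,v'_1$ in turn. This gives
\begin{equation}\label{e:chain}
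 \int_{[-2W,2W]^n}|\det J'|^{-s}\,dv'\le C_{s,W}\,\kappa^n\prod_i|b_i|^{-1/\log W}.
\end{equation}

Now split the integral in the statement according to the set
$I:=\{j:|v_j|\le W\}$, and fix the variables outside $I$. The complement of $I$
is a union of maximal runs $\varrho$ of consecutive indices. Let $J_\varrho$ be
the corresponding blocks. In the continued fraction of $J_\varrho$, started from
either end, the denominator at $j$ has modulus at least $|v_j|-1$. Hence
$|\det J_\varrho|\ge\prod_{j\in\varrho}(|v_j|/2)$, and the first and last
diagonal entries of $J_\varrho^{-1}$ have modulus at most $1$. By the Schur
complement formula,
\begin{equation*}
 \det J=\det J'\,\prod_\varrho\det J_\varrho ,
\end{equation*}
where $J'$ is a Jacobi matrix indexed by $I$. Its diagonal entries are the
$v_j$, $j\in I$, shifted by at most $2$. Its off-diagonal entries are $1$
between adjacent indices and $\pm1/\det J_\varrho$ across a run $\varrho$. The
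shifts and the off-diagonal entries depend only on the fixed variables. By
\eqref{e:chain}, the integral over $(v_j)_{j\in I}$ is at most
\begin{equation*}
 C_{s,W}(\kappa d)^{|I|}\prod_\varrho|\det J_\varrho|^{-r}
 \le C_{s,W}(\kappa d)^{|I|}\prod_{j\notin I}(2/|v_j|)^r .
\end{equation*}
It remains to integrate over the other variables and to sum over $I$.
\end{proof}

\end{document}
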